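# Exact weak-coupling boundary between superfluid and Bose glass in the two-dimensional disordered Bose-Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the zero-temperature phase boundary of the two-dimensional Bose-Hubbard model with box disorder in the limit of weak interaction. At fixed filling $n$ it is
$$\Delta_*=\sqrt{6\pi\,ntU/\eta_c}\;\ln(t/U),$$
where $\eta_c\approx1.128$ is the percolation threshold of overlapping discs. For the exact ground state in the thermodynamic limit, we prove that the coherent fraction is positive below this line and that the one-body density matrix decays above it. The empirical square-root law $\Delta_c\propto\sqrt{tU}$ therefore fails by a logarithmic factor. No condensate is assumed, and the Bogoliubov approximation is not used.

## I. Introduction

Optical lattices allow interaction and disorder to be tuned independently. The transition from a superfluid (SF) to a Bose glass (BG) [1] has been probed in three-dimensional speckle potentials [2] and in two-dimensional quasicrystals [3]. Its position at weak interaction is hard to compute, because the relevant lengths diverge.

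Falco, Nattermann and Pokrovsky [4], and Shklovskii [5], described the insulator as a set of condensate lakes in rare potential wells. They placed the transition where the interaction energy reaches the disorder energy on the Larkin scale. In two dimensions this gives $\Delta_c\propto\sqrt{ntU}$, the law that Söyler *et al.* used alongside their Monte Carlo phase diagram [6]. Wang and Jiang [7] extrapolated the Bogoliubov coherent fraction beyond its range of validity and estimated $\Delta_c\approx8\sqrt{tU}$. A percolative mechanism was proposed in [8].

Rigorous work covers other settings: the disordered Tonks-Girardeau gas [9], random media with volume-dependent interactions [10], and recently the clean dilute gas in three dimensions [11]. We know of no rigorous determination of the two-dimensional boundary.

In this work we obtain its exact asymptotic form. Each lake holds roughly $1/U$ particles, so two lakes stay phase locked across a distance of $2\ln(1/U)$ decay lengths. Order appears when these long links percolate.

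Section II states the result and computes the particle density. Section III proves decay on one side of the boundary and order on the other. Section IV relates the result to simulations and experiments, and Section V summarizes.

## II. The model and the particle density

### A. Hamiltonian and result

Set $t=1$. On a square torus $\Lambda$ consider
$$H=\sum_{x,y}a_x^\dagger(h-\mu)_{xy}a_y+\frac U2\sum_x\hat n_x(\hat n_x-1),\qquad h=-\nabla^2+V .\tag{1}$$
Here $\nabla^2f_x=\sum_{y\sim x}(f_y-f_x)$. The $V_x$ are independent and uniform on $[-\Delta,\Delta]$, with variance $\sigma^2=\Delta^2/3$. For $B\subset\Lambda$, let $h_B$ be the restriction of the matrix $h$, let $\lambda(B)$ be its lowest eigenvalue, and let $H_B$ be the corresponding Hamiltonian.

The ground state in Fock space is almost surely unique. Write $E_0$ for its energy, $\gamma(x,y)=\langle a_x^\dagger a_y\rangle$ and $\rho_x=\gamma(x,x)$. The pressure and the coherent density are
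$$\mathcal P(\mu)=-\lim_\Lambda\frac{\mathbb EE_0}{|\Lambda|},\qquad n_0=\liminf_\Lambda\frac1{|\Lambda|^2}\sum_{x,y}\mathbb E\gamma(x,y).$$
A chemical potential has filling $n$ if $\mathcal P'(\mu-)\le n\le\mathcal P'(\mu+)$.

Join points of a planar Poisson process of intensity $\varrho$ when their distance is at most $r$. An infinite cluster appears when $\pi\varrho r^2/4$ exceeds a constant $\eta_c$. Numerically $\eta_c=1.12809$ [12]. Put $\mathcal L=\ln(1/U)$ and $\Delta_*=\sqrt{6\pi nU/\eta_c}\,\mathcal L$.

**Theorem.** Fix $n>0$, $0<\epsilon<1$ and $b>1$. Let $U$ be sufficiently small, let $\sqrt U/b\le\Delta\le\sqrt U\mathcal L^b$, and let $\mu$ have filling $n$.

(a) If $\Delta\le(1-\epsilon)\Delta_*$, then $n_0>0$.

(b) If $\Delta\ge(1+\epsilon)\Delta_*$, then $\mathbb E\gamma(x,y)\le C_U\exp(-c_U|x-y|^{1/7})$ uniformly in $\Lambda$, with $c_U>0$. In particular $n_0=0$.

We call these phases SF and BG. Since $\Delta\gg U$, the usual criterion [1] leaves no room for a Mott phase.

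**Notation.** Let $S=\inf(\|\nabla u\|_2^2+\|u\|_2^2)/\|u\|_4^2$, taken over functions on $\mathbb R^2$. Define
$$s=\ln\mathcal L,\qquad\kappa=\frac{2\sigma\sqrt s}S,\qquad R=\frac{2\mathcal L}\kappa,\qquad\ell=\lceil s^2/\sigma\rceil,\qquad\ell'=\lceil s/\sigma\rceil .$$
Note that $\sigma=U^{1/2+o(1)}$. Limits refer to $U\to0$, and "w.h.p." means with probability tending to one. The constants $c,C>0$ do not depend on $U$, $\Delta$ or $\Lambda$.

Tile the lattice by *cells* of side $\ell$. Cover their boundaries by *seams*, which are squares of side $\ell'$, using $O(s)$ per cell. Choose $\sum_j\theta_j^2=1$, with one $\theta_j$ supported in each cell or seam and $\sum_j|\nabla\theta_j|^2\le C/\ell'^2$. The IMS localization formula gives
$$\langle\psi,h\psi\rangle\ge\sum_j\langle\theta_j\psi,h\theta_j\psi\rangle-C\sigma^2s^{-2}\|\psi\|^2.\tag{2}$$

In the ground state of $H_B$ we have $\langle a_x^\dagger[H_B,a_x]\rangle\ge0$. Combining this with $\gamma(x,y)^2\le\rho_x\rho_y$ and $\langle\hat n_x^2\rangle\ge\rho_x^2$ gives
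$$(h_B-\mu-U)\sqrt\rho+U\rho^{3/2}\le0.\tag{3}$$
Evaluating at the maximum of $\rho$ shows that $\rho_x\le1+(\mu+\Delta)_+/U$.

### B. Short-wavelength disorder

The short wavelengths of $V$ mainly shift the band edge. We remove them by a lattice version of the exponential transformation of Hairer and Labbé [13].

**Lemma 1.** Let the $V_x$ be independent and centred with variance $\sigma^2$, each uniform or Gaussian. Let $m$ be a power of 2 with $\varepsilon=\sigma m\in[1/(2\mathcal L),1]$. There are a constant $c_m=O(\sigma^2\mathcal L)$ and a field $\vartheta=e^{-\chi}$ with the following property.

For each square $Q$ of side between $m$ and $\mathcal L^C/\sigma$ there is a variable $X\ge1$, determined by $V$ within distance $5m$ of $Q$, with
$$\mathbb P(X>x)\le C|Q|m^{-2}e^{-cx^2}+U^{100}.$$
If $\varepsilon X\le1$, then on $Q$ we have $|\chi|\le C\varepsilon X$, $|\nabla\chi|\le C\sigma\mathcal L$ and $|h\vartheta|\le C\sigma^2\mathcal L^2$. Moreover, for $u$ supported in $Q$,
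$$\big|\langle\vartheta u,(h+c_m)\vartheta u\rangle-\|\nabla u\|^2\big|\le CX\big(\varepsilon\|\nabla u\|^2+\varepsilon^{-1}\sigma^2\|u\|^2\big).\tag{4}$$

*Proof.* Take the lattice Green function, normalized to vanish at $(m,0)$, and cut it off smoothly on scale $m$. This gives $g$, supported in $|x|\le m$, with
$$-\nabla^2g=\delta_0-k,\qquad|\nabla g|\le\frac C{1+|x|},\qquad|k|+m|\nabla k|\le\frac C{m^2}.$$
Put $\chi=g*V$, $Z_x=\frac12\sum_{y\sim x}(\chi_y-\chi_x)^2$ and $c_m=\mathbb EZ_x$. By Hoeffding's inequality, $|\nabla\chi|\le C\sigma\mathcal L$ on $Q$ except with probability $U^{100}$. Set $X=\infty$ on the exceptional event. Otherwise
$$h\vartheta/\vartheta=k*V-Z+O(\sigma^3\mathcal L^3).$$

Let $Z^{(r)}$ be the average of $Z-c_m$ over dyadic squares of side $r\le m$. It is a centred quadratic form in $V$. The inner product of two gradients of $g$ at separation $z$ is $O(\ln(2+m/(1+|z|)))$. Hence this form has Hilbert-Schmidt norm $O(\ln(2m/r))$.

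The Hanson-Wright inequality [14] says that a form of Hilbert-Schmidt norm $a$ exceeds $\sigma^2ax^2$ with probability at most $Ce^{-cx^2}$. The increments of $\chi$ are subgaussian on the scale $\varepsilon(|x-y|/m)^{1/2}$. A union bound and dyadic chaining therefore give an $X$ with the stated tail such that
$$|\chi|\le C\varepsilon X,\qquad|\chi_x-\chi_y|\le C\varepsilon X(|x-y|/m)^{1/3},$$
$$|k*V|\le C\sigma^2X/\varepsilon,\qquad|Z^{(r)}|\le C\sigma^2X^2\ln^2(2m/r).$$

Let $F=\vartheta^2u^2$, with dyadic averages $F^{(r)}$. Then $\|F-F^{(r)}\|_1\le C(r/m)^{1/3}\|u\|^2+Cr\|u\|\|\nabla u\|$. Telescoping gives
$$\langle Z-c_m,F\rangle=\langle Z^{(m)},F\rangle+\sum_{r<m}\langle Z^{(r)}-Z^{(2r)},F-F^{(2r)}\rangle .$$
This is at most $C\sigma^2X^2(\|u\|^2+m\|u\|\|\nabla u\|)$ in absolute value. Equation (4) now follows from the identity
$$\langle\vartheta u,h\vartheta u\rangle=\sum_{\langle xy\rangle}\vartheta_x\vartheta_y(u_x-u_y)^2+\sum_xu_x^2\vartheta_x(h\vartheta)_x.\qquad\square\tag{5}$$

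We use the lemma on two scales.

*The scale $\varepsilon\asymp1/\mathcal L$.* Call $Q$ *tame* if $X\le C\sqrt{\mathcal L}$. This fails with probability at most $2U^{100}$. Put $E=\sigma^2\mathcal L^3$. Equation (5) and the lattice bound $\|\psi\|_\infty^2\le C\mathcal L(\|\nabla\psi\|^2+\sigma^2\|\psi\|^2)$ give, on a tame square,
$$h+E\ge E/2,\qquad\|\nabla\psi\|^2+\|\psi\|_\infty^2\le\mathcal L^C\langle\psi,(h+E)\psi\rangle.\tag{6}$$
If $B$ lies in a tame square and $\mu\le E$, then (3), evaluated at the maximum of $\sqrt\rho/\vartheta$, gives $\rho_x\le\mathcal L^C$.

*The scale $\varepsilon\asymp s^{-3/4}$.* Write $c_*$ for this $c_m$. Call a cell *calm* if $X\le s^{1/8}$ for the surrounding $3\times3$ array of cells, and *rough* otherwise. A cell is rough with probability at most $e^{-cs^{1/4}}$. Near a calm cell, the right side of (4) is $o(1)(\|\nabla u\|^2+\kappa^2\|u\|^2)$.

### C. Lakes and the equation of state

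For a cell $B$ define
$$d_\mu=\sup_{\operatorname{supp}\psi\subset B}\frac{-\langle\psi,(h-\mu)\psi\rangle}{\|\psi\|_4^2}.$$
Then $d_\mu>0$ exactly when $\lambda(B)<\mu$. The Gross-Pitaevskii functional $\langle\psi,(h-\mu)\psi\rangle+\frac U2\|\psi\|_4^4$ has minimum $-(d_\mu)_+^2/2U$ in the cell.

The exponential order of Lifshitz tails for white noise is known [15]. We need ratios of tail probabilities on the lattice.

**Lemma 2.** There is $\mu_1=-c_*-(1+o(1))\kappa^2$ with the following property. Put $\mu_\eta=\mu_1+2S^{-2}\sigma^2\ln\eta$ and $q=4\ell^2/\pi R^2$. Locally uniformly in $\eta>0$,
$$\mathbb P(\lambda(B)<\mu_\eta)=(1+o(1))\,\eta q,\qquad\mathbb E(d_{\mu_\eta})_+^2=(1+o(1))\frac{\sigma^2}{2s}\,\eta q.\tag{7}$$

*Proof. Gaussian disorder.* Let $\mathsf N$ be the normal distribution function, and let $F(\mu,r)=\mathsf N^{-1}(\mathbb P(d_\mu\le r))$. The variable $d_\mu$ is 1-Lipschitz in $V\in\ell^2$ and jointly convex in $(\mu,V)$. We use three Gaussian inequalities [16].

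- Isoperimetry gives $\partial_rF\ge1/\sigma$.
- Ehrhard's inequality makes $F$ jointly concave.
- Translating a set by a vector of length $\alpha$ changes $\mathsf N^{-1}$ of its probability by at most $\alpha/\sigma$.

Write $\mu=-c_*-\nu\kappa^2$ with $\nu\in[\frac12,2]$. By scaling and piecewise linear interpolation, the infimum of $(\|\nabla u\|^2+\nu\kappa^2\|u\|^2)/\|u\|_4^2$ in a cell is $(1+o(1))S\kappa\sqrt\nu$. Let $u_*$ attain it.

On the calm event, (4) gives $d_\mu\le-(1-o(1))S\kappa\sqrt\nu$. Subtracting $\alpha u_*^2/\|u_*\|_4^2$ from a calm potential and testing with $\vartheta u_*$ gives $d_\mu\ge(1-o(1))\alpha-(1+o(1))S\kappa\sqrt\nu$. The first and third inequalities therefore imply
$$\frac{F(\mu,r)}{2\sqrt s}-\sqrt\nu-\frac r{S\kappa}\to0\qquad(|r|\le S\kappa/2).$$

Define $\mu_1$ by $\mathbb P(d_{\mu_1}>0)=q$. Since $q=e^{-(2+o(1))s}$, it corresponds to $\nu\to1$. Convergence of concave functions to a smooth limit implies convergence of their slopes. Hence
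$$F\Big(\mu_\eta,\frac{\sigma y}{2\sqrt s}\Big)-F(\mu_1,0)=\frac{y-\ln\eta+o(1)}{2\sqrt s}.$$
It follows that $\mathbb P(d_{\mu_\eta}>\sigma y/2\sqrt s)=(1+o(1))\eta qe^{-y}$. Isoperimetry dominates the tail by $Cqe^{-y/2}$ for all $y\ge0$. Integrating proves (7).

*Uniform disorder.* Let $0\le r\le\sigma\mathcal L^C$. The quadratic form of $h$ is convex in $\psi^2$ for $\psi\ge0$. By the minimax theorem, $d_\mu\le r$ is therefore equivalent to
$$\lambda_r:=\max_{\|w\|_2\le r}\lambda_{\min}(h_B+w)\ge\mu.$$
Enlarge $E$ by a power of $\mathcal L$. On a tame cell, (6) then holds up to constants for every $h+w$.

Replacing $w$ by its averages over squares of side $r_0$ changes the form by at most $Crr_0\|\psi\|_\infty\|\nabla\psi\|$. Thus, for any fixed $p$, restricting $w$ to a deterministic set $\mathcal W$ of $\exp(\mathcal L^C)$ step functions changes $\lambda_r+E$ by a factor $1+O(\mathcal L^{-p})$. For an integer $j$ equal to a large power of $\mathcal L$, rounded up, the quantity
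$$\Xi=\frac1j\ln\sum_{w\in\mathcal W}\big[\operatorname{tr}(h_B+w+E)^{-j}\big]^{-1}$$
is within $O(\mathcal L^{-p})$ of $\ln(\lambda_r+E)$.

By (6), the diagonal entries of the resolvent are at most $\mathcal L^C$. Hölder's inequality for traces then bounds the first three derivatives of $\Xi$ in any $V_x$ by $\mathcal L^C$. These bounds survive changing that one variable by at most $\sigma\mathcal L$.

Now replace the variables one at a time by Gaussians inside a smoothed step function of $\Xi$ (Lindeberg's method). The first two moments agree, so the total error is $\ell^2\sigma^3\mathcal L^C=\sigma\mathcal L^C$. Thus $\mathbb P(d_\mu>r)$ lies between the Gaussian probabilities at $\mu\pm\sigma^2/\mathcal L$, up to an error $\sigma^{1/2}$.

Finally, $d_\mu\le\sigma\mathcal L^C$ on tame cells, and $d_\mu\le C\sigma\ell$ always. Integrating in $r$ transfers (7). $\square$

Call a cell an *$\eta$-lake* if $\lambda(B)<\mu_\eta$. Different cells are independent. In units of $R$, the centres of the $\eta$-lakes therefore converge to a Poisson process of intensity $4\eta/\pi$.

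**Proposition 1.** If $U/\sigma^2\to0$, then
$$\mathcal P'(\mu_\eta\pm)=(1+o(1))\frac{\eta\sigma^2}{2\pi U\mathcal L^2}=(1+o(1))\,n\,\frac\eta{\eta_c}\Big(\frac\Delta{\Delta_*}\Big)^2.\tag{8}$$
If $\sigma^2/U$ stays bounded, then $\mathcal P'(\mu_\eta\pm)\to0$.

*Proof.* A coherent state built from the nonnegative minimizers in the cells gives $\mathcal P(\mu)\ge\mathbb E(d_\mu)_+^2/2U\ell^2$.

Conversely, the two inequalities used for (3) show that $E_0$ is at least the Gross-Pitaevskii energy of $\sqrt\rho$ at $\mu+U/2$. Localize this energy with (2) and $\sum\theta_j^4\le1$. A cell contains about $s^2$ disjoint squares of side $\ell'$, and nonnegative trial functions in them can be added. So the $O(s)$ seams of a cell contribute a fraction $O(1/s)$ of its mean energy. By (7),
$$1-o(1)\le\mathcal P(\mu_\eta)\,\frac{\pi S^2U\mathcal L^2}{\eta\sigma^4}\le(1+o(1))\,e^{S^2U/4\sigma^2}.$$
Both claims follow from convexity of $\mathcal P$ in $\mu$. $\square$

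### D. Decay between lakes

For a weight $W$ put $[W]_x=\sum_{y\sim x}(\cosh(W_y-W_x)-1)$. This is convex in $W$. For real $\psi$,
$$\langle\psi,e^Whe^{-W}\psi\rangle\ge\langle\psi,(h-[W])\psi\rangle.\tag{9}$$

**Lemma 3.** Fix $\eta,\eta'$ and $A$, and let $\Omega$ be a square of side $AR$. There is $\delta=o(1)$, with $\delta\ge1/s$, such that the following hold w.h.p.

(i) For every nonempty $\mathcal C\subset\Omega$ and $0\le r\le2R$ there is a weight $W\ge0$ with $|W_x-W_y|\le\kappa$ on edges, such that on $\Omega$
$$W=\kappa\min(r,\operatorname{dist}(\cdot,\mathcal C))+o(\mathcal L),\qquad h-\mu_\eta-[W]\ge-\delta^2\kappa^2.$$
If $\eta'>\eta$, the last bound improves to $+c\sigma^2$ on functions that vanish on all $\eta'$-lakes.

(ii) Let $u>0$ satisfy $(h_J-\mu_\eta+\delta\kappa^2)u\ge0$ on a disc $J\subset\Omega$. Then $u_y\ge u_xe^{-\kappa|x-y|-o(\mathcal L)}$ for all $x,y\in J$ farther than $5\ell$ from its boundary.

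*Proof.* W.h.p. the following hold throughout $\Omega$.

- Every cell has $X\le C\sqrt s$ and, by (7), $\lambda\ge\mu_\eta-\sqrt s\,\sigma^2$.
- No seam has $\lambda<\max(\mu_\eta,\mu_{\eta'})$. Each seam has probability $O(q/s^2)$ of this, since a cell contains about $s^2$ independent copies of it.
- Every connected set of $k$ cells contains at most $C(s^{-1/4}k+s)$ cells that are rough or adjacent to a rough cell. This is a union bound over at most $\mathcal L^2C^k$ sets, using finite-range dependence.

Let $\delta\to0$ slowly. Equations (2) and (4) give
$$h-\mu_\eta\ge(1-\delta)\kappa^2\mathbf 1_{\rm calm}-\delta^2\kappa^2.$$
On functions vanishing on the $\eta'$-lakes, the last term may be replaced by $+c\sigma^2$.

Measure the length of a curve only outside the rough cells and their neighbours. A nearly shortest curve that meets $j$ such cells meets at most $C(j+R/\ell)$ cells in all. The third property then gives $j\ell=o(R)$. So the resulting distance differs from the Euclidean one by $o(R)$.

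Truncate this distance from $\mathcal C$ at $r$, mollify it on scale $1/\kappa$, and multiply by $(1-\delta)\kappa$. The result satisfies $[W]\le(1-\delta)\kappa^2\mathbf 1_{\rm calm}$. This proves (i).

For (ii), identity (5) with $u$ in place of $\vartheta$ gives
$$\sum_{\langle xy\rangle}u_xu_y\Big(\frac{\psi_x}{u_x}-\frac{\psi_y}{u_y}\Big)^2\le\langle\psi,(h-\mu_\eta+\delta\kappa^2)\psi\rangle.$$
Take $\psi=\vartheta\theta$, where $\theta=1$ on a square of side $\ell+2$ and falls to zero within distance $\ell'$. Put $f=\ln(u/\vartheta)$. By (4), the mean of $|\nabla f|^2$ on the square is at most $(1+o(1))\kappa^2$ if its centre lies in a calm cell. It is at most $Cs^{1/4}\kappa^2$ in any case.

Slide the square along the segment from $x$ to $y$. The average over it of the bilinear interpolation of $f$ changes by at most
$$(1+o(1))\kappa|x-y|+Cs^{1/8}\kappa(s^{-1/4}R+s\ell)=\kappa|x-y|+o(\mathcal L).$$
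At either end, $f$ differs from this average by at most $C\sqrt{\ln\ell}\,\|\nabla f\|_2\le\sqrt{\mathcal L}\,s^C=o(\mathcal L)$. $\square$

## III. Disorder effect on the coherent fraction

### A. The Bose glass

**Proposition 2.** Fix $\eta<\eta_c$. For small $U$, the decay in part (b) of the Theorem holds for all $\mu\le\mu_\eta$.

Let $K$ be $H_B$ minus its ground-state energy. Let $\mathrm{gap}_B$ be the lowest value of $K$ with one particle added or removed, and let $\rho_B$ be the maximal density. Define
$$G_B(x,y)=\langle a_yK^{-1}a_x^\dagger\rangle+\langle a_x^\dagger K^{-1}a_y\rangle,\qquad\Theta_B(x)=\sum_{u\in B,\ v\notin B,\ u\sim v}G_B(x,u),$$
with $G_B=0$ outside $B$. Then $0\le G_B\le2(\rho_B+1)/\mathrm{gap}_B$. If $h_B>\mu$, the ground state is the vacuum and $G_B=(h_B-\mu)^{-1}$.

The next lemma is a bosonic analogue of the Simon-Lieb inequality [17].

**Lemma 4.** For $x\in B\subset B'$,
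$$G_{B'}(x,y)\le G_B(x,y)+\sum_{u\in B,\ v\in B'\setminus B,\ u\sim v}G_B(x,u)\,G_{B'}(v,y).\tag{10}$$
Also $\gamma(x,y)\le(\rho_\Lambda+1)\Theta_B(x)$ for $y\notin B$.

*Proof.* Let $A$ be a nonnegative matrix. Let $g_A(a,b)$ be the permanent of $A$ with column $a$ and row $b$ deleted, divided by $\operatorname{per}A$. For a principal submatrix $A_0$ on an index set $I\ni a$, we claim that
$$g_A(a,b)\le g_{A_0}(a,b)+\sum_{c\in I,\ e\notin I}g_{A_0}(a,c)A_{ce}\,g_A(e,b).\tag{11}$$

Superpose a matching of $A$ that misses column $a$ and row $b$ with a perfect matching of $A_0$. Follow the alternating path from column $a$. It either ends at row $b$, or first leaves $I$ along an edge $(c,e)$ of the first matching. Exchange the two matchings along the path up to that point, and delete $(c,e)$ in the second case. The resulting pair is counted on the right of (11), with the same weight. The map is injective, because the path can be retraced from $a$. This proves (11).

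Now divide a circle of imaginary time into $p$ steps $\tau_0$, with $\mathcal N=1/\tau_0U$ an integer. Give each site $\mathcal N$ channels at each time. Let $A$ be the identity plus the matrix that connects every channel at $(x,k)$ to every channel at $(y,k+1)$ with weight $[1-\tau_0(h-\mu)]_{xy}/\mathcal N$.

The permanent sums over families of disjoint world lines. The probability that $\hat n$ particles choose different channels is $\prod_{j<\hat n}(1-j/\mathcal N)$. Hence
$$\operatorname{per}A=\operatorname{Tr}\Big[\big(1-\tau_0(h-\mu)\big)^{\otimes}\prod_x\prod_{j<\hat n_x}(1-j\tau_0U)_+\Big]^p,$$
where $\otimes$ denotes second quantization.

As $\tau_0\to0$, Trotter's formula gives the partition function of (1). The sum over particle numbers is dominated, since the product is at most $\exp[-\tau_0U\sum\hat n_x(\hat n_x-1)/2]$. For $a\ne b$, the quantity $\mathcal Ng_A(a,b)$ converges to the thermal Green function. The terms $c=a$ and $e=b$ in (11) are smaller by a factor $O(\tau_0)$.

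Thus (10) holds for thermal Green functions, with a convolution in time. Integrate over the time of $b$, or take equal times, and let the temperature tend to zero. This gives the two claims. $\square$

Taking $B$ to be one site shows that $G_{B'}(x,\cdot)$ is a subsolution of $h-\mu$, and hence of $h-\mu_\eta$, away from $x$. If $B$ and its outer boundary $\partial B$ lie in $B'$, summing (10) gives
$$\Theta_{B'}(x)\le\Theta_B(x)\max_{v\in\partial B}\Theta_{B'}(v).\tag{12}$$

**Lemma 5.** For $\mu\le\mu_\eta$ and $0<e\le\sigma^2$,
$$\mathbb P(\mathrm{gap}_B\le e)\le Ce\,\ln^2(|B|/e)\,\sigma^{-1}|B|^{3/2}\,U^{-1}.\tag{13}$$
If $\operatorname{diam}B\le\mathcal L^C/\sigma$ and $e\ge U^3$, the last factor can be replaced by $\mathcal L^C$.

*Proof.* Choose smooth functions with $\sum_k\varphi_k^2=1$ on $(-1,1)$. Take $\varphi_k$ supported where $1-|v|\asymp2^{-k}$, with $|\varphi_k'|\le C2^k$ and $\int\varphi_k^2\asymp2^{-k}$. This writes the uniform law as a mixture. Each site receives label $k$ with probability $O(2^{-k})$, and its conditional law has Fisher information $O(4^k/\sigma^2)$.

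Except with probability $Ce$, all labels are at most $k_*=\lceil\log_2(|B|/e)\rceil$. Condition on such labels, and let $B_k$ be the set of sites with label $k$. Let $F$ be the conditional mean of minus the ground-state energy, as a function of uniform shifts of $V$ on the sets $B_k$. It is convex and twice differentiable.

The derivative of the energy in $V_y$ is $\rho_y$. Integration by parts therefore gives $\partial_k^2F\le\mathbb E[\rho_B|B_k||Z_k|]$, where the score $Z_k$ has conditional variance $O(4^k|B_k|/\sigma^2)$. Averaging over labels,
$$\mathbb E\,|B_k||Z_k|\le C\sigma^{-1}2^k\,\mathbb E|B_k|^{3/2}\le C\sigma^{-1}|B|^{3/2}.$$
A change of $\mu$ shifts all the $B_k$ together, so convexity gives $\partial_\mu^2F\le(k_*+1)\sum_k\partial_k^2F$.

If $\mathrm{gap}_B\le e$, the particle number increases by at least one between $\mu-2e$ and $\mu+2e$. Integrating $\partial_\mu^2F$ over this interval, with $\rho_B\le1/U$, proves (13). For the improvement, use $\rho_B\le\mathcal L^C$ on the tame event and the Cauchy-Schwarz inequality on its complement. $\square$

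*Proof of Proposition 2. First scale.* Choose $\eta'>\eta$ and small $\beta>0$ with $(1+\beta)^2\eta'<\eta_c$. Link $\eta'$-lakes whose centres are within $(1+\beta)R$.

Subcritical Poisson clusters have exponentially decaying diameters [18]. Take $A$ large and then $U$ small. With probability as close to one as we wish, a square $\Omega$ of side $10AR$ then has these properties: it is tame, it satisfies Lemma 3, it contains at most $A^3$ lakes, and all its clusters have diameter at most $\sqrt AR$.

For a site $x$ in the central half of $\Omega$, choose $B$ and $\mathcal C$ as follows. Write $w=G_B(x,\cdot)$.

1. Suppose $x$ is within $\beta R/4$ of a lake. Let $B$ be the neighbourhood of radius $(1+\beta)R-5\ell$ of the lake centres in that cluster. Let $\mathcal C$ consist of these lakes and $x$. There are at most $\mathcal L^C$ possible sets $B$. By Lemma 5, w.h.p. all of them have gap at least $U^{2+\beta}$. Hence $\max w\le U^{-2-\beta-o(1)}$.

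2. Otherwise let $B$ be the disc of radius $\beta R/8$ about $x$, and let $\mathcal C=\{x\}$. Lemma 3 gives $h_B-\mu\ge c\sigma^2$. Then (6) gives $\max w\le\mathcal L^C$.

Take $W$ from Lemma 3 with $r=2R$. Let $F=\theta e^W$, where $\theta$ vanishes on $\mathcal C$ and rises to 1 within distance $\ell$. Since $w$ is a subsolution,
$$\langle Fw,(h-\mu_\eta)Fw\rangle\le\sum_{\langle yz\rangle}w_yw_z(F_y-F_z)^2\le\langle Fw,[W]Fw\rangle+\sigma^2U^{-o(1)}\|w\|^2.$$
The function $Fw$ vanishes on all lakes. Lemma 3 therefore gives $\|Fw\|\le U^{-o(1)}|B|^{1/2}\max w$.

Next let $\theta'$ be a smooth cutoff that equals 1 on the boundary of $B$ and vanishes at depth $\ell$. Test the subsolution inequality against $\theta'\vartheta$, using the field $\vartheta$ of the tame scale. Since $|(h-\mu_\eta)\theta'\vartheta|\le\sigma^2\mathcal L^C$, we get $\Theta_B(x)\le\sigma^2\mathcal L^C\sum w$, where the sum runs over the boundary layer. Combining the two estimates,
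$$\Theta_B(x)\le U^{-o(1)}e^{-\kappa\operatorname{dist}(\mathcal C,\partial B)}\max w.$$
The exponential is at most $U^{2+3\beta/2-o(1)}$ in case 1 and $U^{\beta/4-o(1)}$ in case 2. In both cases $\Theta_B(x)\le U^{\beta/5}$, and $\operatorname{diam}B\le2\sqrt AR$.

*Larger scales.* We use a fixed-energy multiscale argument in the style of [19]. By (13), there is an absolute constant $C_0$ such that
$$\mathbb P(\max\Theta_B>M)\le(|B|/U)^{C_0}M^{-1/2}.\tag{14}$$
Let $\Lambda_L(x)$ be the square of radius $L$ about $x$. Put $L_k=100^k\lfloor AR\rfloor$ and $\xi_k=U^{C_12^k}$, with $C_1$ a large absolute constant. Call $x$ *$k$-regular* if $\Theta_{\Lambda_{L_k}(x)}(x)\le\xi_k$. Let $p_k$ bound the probability that a square of radius $L_k$ contains an irregular site.

Iterate (12) $\lfloor\sqrt A/4\rfloor$ times with the sets found above, and finish with (14). This shows that $p_0$ is as small as we wish if $A$ is large and $U$ is small.

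For the induction, put $B'=\Lambda_{100L_k}(x)$ and $B''=\Lambda_{50L_k}(x)$. Suppose that $\Theta_{B'}$ and $\Theta_{B''}$ are everywhere at most $\xi_k^{-4}$. By (12), $\Theta_{B'}(x)\le\Theta_{B''}(x)\max_{\partial B''}\Theta_{B'}$.

If all sites within $20L_k$ of $x$ are $k$-regular, ten iterations of (12) bound the first factor by $\xi_k^6$. If all sites within $20L_k$ of $\partial B''$ are $k$-regular, they bound the second factor by $\xi_k^6$. In either case $x$ is $(k+1)$-regular.

Failure therefore requires a violation of the a priori bounds, or two irregular sites about $10L_k$ apart, which are independent events. Hence $p_{k+1}\le Cp_k^2+\xi_k$ with $C$ absolute, and so $p_k\le C4^{-2^k}$.

For $|x-y|_\infty>2L_k$, Lemma 4 gives $\mathbb E\gamma(x,y)\le C(\xi_k+p_k)/U$. Since $\ln2/\ln100>1/7$, the proposition follows. $\square$

### B. The superfluid

**Proposition 3.** Fix $\eta>\eta_c$. For small $U$, we have $n_0>0$ for all $\mu\ge\bar\mu:=\mu_\eta$.

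We steer an added particle along a random route and bound a second moment by the encounters of two routes. This strategy comes from [20, 21] and was applied to the clean Bose gas in [11]. Here the routes run through space and imaginary time. The comparison must also be sharp enough to resolve the threshold $R$.

Choose $\eta'\in(\eta_c,\eta)$ and $\beta>0$ with $(1-\beta)^2\eta'>\eta_c$. Link $\eta'$-lakes whose centres are within $(1-\beta)R$. Steps 1-3 concern lakes inside tame squares on which Lemma 3 holds.

**Step 1: moving one particle.** Each lake contains a connected domain $D$ with $\lambda(D)\le\bar\mu-c\sigma^2$ and spectral gap at least $\sigma^2/\mathcal L^2$. Indeed, if the gap is smaller, pass to the smaller nodal set of the second eigenfunction, and then to its lowest component. This halves the volume and raises $\lambda$ by at most $\sigma^2/\mathcal L^2$. It can happen only $O(\mathcal L)$ times. Let $\phi\ge0$ be the normalized ground state of $D$.

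Consider linked lakes at distance $r$, with states $\phi$ and $\phi'$. Let $J$ be the disc of radius $2R$ about the first, and put $\tau_*=10\mathcal L/\delta\kappa^2$. We claim that
$$I:=\langle\phi',e^{-\tau_*(h_J-\bar\mu)}\phi\rangle\ge e^{-\kappa r-o(\mathcal L)}.\tag{15}$$
The function $u=(h_J-\bar\mu+\delta\kappa^2)^{-1}\phi$ satisfies $\langle\phi,u\rangle\ge\kappa^{-2}$. Also $\|\phi\|_1\le\ell$, and $\|\phi'\|_1\ge\mathcal L^{-C}/\sigma$ by (6). Lemma 3(ii) therefore gives $\langle\phi',u\rangle\ge\kappa^{-2}e^{-\kappa r-o(\mathcal L)}$.

Write this resolvent as a time integral. By Lemma 3(i), times beyond $\tau_*$ contribute $O(U^5/\delta\kappa^2)$. The matrix element in (15) is nondecreasing in time, because $e^{-\tau(h_J-\bar\mu)}\phi'\ge\phi'$ pointwise. This proves (15).

A *protocol* evolves a function by $\dot f=-\tilde hf$, where $\tilde h=h_D-\mu+v$ for a current domain $D$ and a current constant $v$. There are two modes.

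- *Waiting* uses a lake domain and $v=\mu-\lambda(D)\ge\mu-\bar\mu+c\sigma^2$.
- *Jumping* uses the domain $J$ and $v=\mu-\bar\mu$ for time $\tau_*$. At the end, $f$ is restricted to the new lake domain and multiplied by $1/I$.

Divide time into *epochs* of length $T_0\asymp\sigma^{-2}U^{-1+\beta/2}$. Divide the middle third of each epoch into slots of length $\sigma^{-2}\mathcal L^2$. An epoch contains at most one jump, placed at the centre of an independent, uniformly chosen slot.

By the spectral gap, the propagator of epoch $k$ is $P_k=|\phi_k\rangle\langle\phi_{k-1}|+O(U^{10})$. Start from $f_0=\phi_0$, and rescale each $P_k$ so that $\langle\phi_k,f_k\rangle=1$. Then
$$f_k=\phi_k+O(U^{10}),\qquad\|P_k\cdots P_{j+1}\|\le C\quad(j<k).\tag{16}$$

To see this, note that $P_k$ maps the cone $\|\psi\|\le2\langle\phi_{k-1},\psi\rangle$ to within angle $O(U^{10})$ of $\phi_k$. The same holds for the transposes. So the rescalings are $1+O(U^{10})$, and $g=(P_k\cdots P_{j+1})^T\phi_k$ is nearly parallel to $\phi_j$. Since $\langle g,f_j\rangle=1$, we have $\|g\|\le2$, which bounds the product on the cone. Every unit vector $\psi$ is the difference of the cone vectors $\psi+3\phi_j$ and $3\phi_j$.

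**Step 2: a second-moment inequality.** Let $K_N$ be $H-E_0$ for $N$ labelled particles. By the Perron-Frobenius theorem, $K_N\ge0$ for every $N$, even without symmetrization. From now on $N$ is the particle number of the normalized ground state $\Psi\ge0$.

Take a random protocol $\Gamma$ of duration $T$, with finitely many possible values and with fixed initial and final lakes. For $X=(x_1,\dots,x_{N+1})$ put
$$u_i^\Gamma(X)=\Psi(X\setminus x_i)\,f^\Gamma(x_i).$$
Write $j\approx i$ if $j\ne i$ and $x_j=x_i$, and let $\nu_i$ count such $j$. Let $\Pi_i^\Gamma$ indicate that $x_i$ lies in the current domain. Since $u_j=u_i$ for $j\approx i$,
$$\dot u_i=-\Pi_iK_{N+1}u_i+(\mathcal Bu)_i,\qquad(\mathcal Bu)_i=-vu_i+U\sum_{j\approx i}(2u_j-u_i).$$

For each $X$ form a matrix indexed by $0$ and by the pairs $(\Gamma,i)$, and evolve it as follows:
$$\mathbf M=\begin{pmatrix}\Phi&u^T\\u&M\end{pmatrix},\qquad\dot{\mathbf M}=-\Pi(K_{N+1}\mathbf M)\Pi+\mathcal B\mathbf M+\mathbf M\mathcal B^T.$$
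On the index $0$ we set $\Pi=1$ and $\mathcal B=0$. Restrictions and rescalings act by diagonal congruence. Initially $\Phi=(\sum_iu_i^2)^{1/2}$ and $M=uu^T/\Phi$.

The off-diagonal entries of $-K_{N+1}$ and of $\mathcal B$ are nonnegative. By Trotter's formula, $\mathbf M(X)$ stays positive semidefinite and entrywise nonnegative. Its off-diagonal block is the function $u$ above, and $\Phi_T=e^{-TK_{N+1}}\Phi_0$.

Let $\|M^{\Gamma\Gamma'}\|$ be the $\ell^2$ norm over $X,i,j$. Initially it equals $\sqrt{N+1}$. Let $\mathsf E$ denote the average over independent protocols, and define
$$\mathcal M=\mathsf E\|M_T^{\Gamma\Gamma'}\|/\sqrt{N+1}.$$

At time $T$ put $\bar u=\mathsf Eu^\Gamma$ and $\bar M=\mathsf EM^{\Gamma\Gamma'}$. Positivity gives $|\bar u|^2\le\Phi|\bar M|$ for each $X$, where $|\cdot|$ is the Euclidean norm in the labels. Hölder's inequality then gives
$$\|\bar u\|^2\le\langle|\bar u|,\Phi_T\rangle^{2/3}\|\bar M\|^{2/3}.$$

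By (16), $\|\bar u\|^2\ge N+1$ and $\mathsf Ef_T\le2$. Let $D_{\rm in}$ and $D_{\rm fin}$ be the initial and final domains. Bounding Euclidean norms by sums, we have $\Phi_0\le\sqrt{N+1}\,a^\dagger(\mathbf 1_{D_{\rm in}})\Psi$ and $|\bar u|\le2\sqrt{N+1}\,a^\dagger(\mathbf 1_{D_{\rm fin}})\Psi$. Therefore
$$\big\langle a(\mathbf 1_{D_{\rm fin}})\,e^{-T(H-E_0)}\,a^\dagger(\mathbf 1_{D_{\rm in}})\big\rangle\ge\frac1{2\mathcal M}.\tag{17}$$

**Step 3: the cost of an encounter.** Fix $\Gamma$ and $\Gamma'$, and use primes for the second protocol. Permutation covariance gives $M_{kj}=M_{ij}$ whenever $k\approx i$ and $i,k\ne j$, and likewise in the second index. For $i\ne j$, the equations therefore reduce to
$$\dot M_{ij}=-(K_{N-1}+\tilde h_i+\tilde h'_j)M_{ij}+U\mathbf 1_{i\approx j}\,(2M_{ii}+2M_{jj}-3M_{ij}),$$
$$\dot M_{ii}=-(K_{N+1}+v+v'+2U\nu_i)M_{ii}+2U\sum_{j\approx i}(M_{ij}+M_{ji}).\tag{18}$$
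Here $K_{N-1}$ acts on the unmarked particles, and the marked ones are confined to their domains.

Dropping the term $-3M_{ij}$ increases the solution. Multiply the remaining couplings between diagonal and off-diagonal entries by $z$. The propagator $\mathcal S(z)$ of one epoch is then a power series in $z$ with entrywise nonnegative coefficients. We first bound it at $z=U^{-\beta/8}$.

Put $\hat M_{ij}=e^{w(x_i)+w'(x_j)}M_{ij}$ and $\hat M_{ii}=e^{w_0(x_i)}M_{ii}$. Assume $|w_0-w-w'|\le\ln y$ where both domains meet. The couplings contribute to $\frac12\frac d{d\tau}\|\hat M\|^2$ at most
$$4zyU\sum_{X}\sum_{j\approx i}\hat M_{ii}(\hat M_{ij}+\hat M_{ji})\le\sum_X\Big[2U\sum_i\nu_i\hat M_{ii}^2+8z^2y^2U\sum_{j\approx i}\hat M_{ij}^2\Big].$$
The first term is cancelled by the term $2U\nu_i$ in (18). For the second, (6) gives $\mathbf 1_{i\approx j}\le\mathcal L^C(\tilde h_i-[w]+\sigma^2\mathcal L^C)$ as quadratic forms.

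Suppose $z^2y^2U\le U^c$, and suppose that each of
$$\tilde h-[w],\qquad\tilde h'-[w'],\qquad K_{N+1}+v+v'-[w_0]-\dot w_0$$
is at least $-e$, with $e\ge0$. Then (9) and $K_{N-1}\ge0$ give
$$\frac d{d\tau}\ln\|\hat M\|\le2e+z^2y^2U\sigma^2\mathcal L^C.\tag{19}$$

There are three cases.

1. *Both wait.* Take all weights zero, with $e=0$ and $y=1$. The growth over an epoch is bounded, since $z^2U\sigma^2\mathcal L^CT_0\to0$.

2. *Only $\Gamma$ jumps.* Take $W$ from Lemma 3, with $\mathcal C$ the centre of the starting lake and $r$ the length of the jump. Put $w=w_0=W$ and $w'=0$. Since $K_{N+1}+v+v'\ge(h-\bar\mu)_i$, we may take $e=\delta^2\kappa^2$, and $e\tau_*=o(\mathcal L)$. By (15), removing the weight on arrival cancels the factor $1/I$ up to $U^{-o(1)}$. The total cost is $U^{-o(1)}$.

3. *Both jump in the same slot.* Take
$$w=\tfrac34W,\qquad w'=\tfrac34W',\qquad w_0=\tfrac12(W+W')+\tfrac12(1-\beta)\mathcal L.$$
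Since $0\le W+W'\le4(1-\beta)\mathcal L+o(\mathcal L)$, we may take $y=U^{-(1-\beta)/2-o(1)}$. Thus $z^2y^2U\le U^{3\beta/4-o(1)}$. Convexity of $[\,\cdot\,]$ again allows $e=\delta^2\kappa^2$.

   The constant in $w_0$ is switched on linearly before the jump. The constant left over after the jump is switched off in the same way. Both ramps fit in the slot with $|\dot w_0|\le v+v'$, so their cost is bounded. On arrival, the uncancelled part of $1/II'$ is $e^{\kappa(r+r')/4+o(\mathcal L)}\le U^{-1+\beta-o(1)}$.

Case 3 has probability $U^{1-\beta/2-o(1)}$. Averaging over the slots therefore gives $\mathsf E\|\mathcal S(z)\|\le U^{-o(1)}$.

Write $\mathcal S(1)=\mathcal S_0+\mathcal S_1$. Here $\mathcal S_0$ acts as $e^{-T_0K_{N-1}}\otimes P_k\otimes P_k'$ on off-diagonal entries and as zero on diagonal ones. The uncoupled diagonal evolution has norm at most $U^{-C}e^{-c\sigma^2T_0}$. Every other term of $\mathcal S_1$ carries at least one coupling, and so is bounded entrywise by $\mathcal S(z)/z$. Consequently
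$$\mathsf E\|\mathcal S_1\|\le U^{\beta/9}.$$
If the two domains are disjoint throughout the epoch, then $\mathcal S_1=0$.

Expand the product over epochs. By (16), every run of factors $\mathcal S_0$ has bounded norm. The bounds on $\mathcal S_1$ depend on independent slots. Hence
$$\mathcal M\le C\,\mathsf E\,(1+CU^{\beta/9})^{\#\{\text{epochs in which the domains can meet}\}}.\tag{20}$$

**Step 4: routes.** Group cells into blocks of side about $AR$. Call a block *good* if the following hold.

- Its $7\times7$ neighbourhood is tame and satisfies Lemma 3.
- The block contains a cluster of lakes of diameter at least $AR/2$.
- Its $5\times5$ neighbourhood contains exactly one such cluster, and at most $A^3$ lakes.

For a supercritical Poisson process, a large square contains a crossing cluster and no other cluster of macroscopic diameter, with probability tending to one [18]. So bad blocks have arbitrarily small probability if $A$ is large and $U$ is small. They have finite-range dependence.

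Choose a *hub* lake in the large cluster of each good block. The hubs of good blocks within distance 2 can be joined in one *period* of $A^3$ epochs.

For a block $\mathbf z$ and an integer $p\ge0$, let $\mathcal H(\mathbf z,p)$ be the following event. Some self-avoiding path of at most $2p$ steps, each of sup-norm at most 2, contains $p$ bad blocks and ends within distance $p$ of $\mathbf z$. Counting paths gives $\mathbb P(\mathcal H(\mathbf z,p))\le e^{-3p}$. Let $\mathfrak h(\mathbf z)$ be the largest $p$ for which this event occurs.

Let the torus be between $10L$ and $11L$ blocks wide, with $L$ large. Extend $V$ independently to the plane in order to define $\mathfrak h$. Take blocks $\mathbf z\in[-L,-L/2]\times[0,L/2]$ and $\mathbf z'\in[L/2,L]\times[0,L/2]$, with horizontal separation $L'$. Let $\mathcal A$ be the event that $\mathfrak h(\mathbf z)=\mathfrak h(\mathbf z')=0$ and that $\mathfrak h\le L$ throughout the torus. Then $\mathbb P(\mathcal A)\ge1/2$.

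Number the columns from $\mathbf z$ to $\mathbf z'$ by $0\le i\le L'$. Following the idea of unpredictable paths [20, 22], define
$$\zeta(i)=c\sum_{j,l}2^{-j/4}\omega_{jl}\,(2^j-|i-l2^j|)_+.$$
The sum runs over tents with $j\ge0$ supported in $[0,L']$. The $\omega_{jl}$ are independent and uniform on $[-1,1]$, and $c$ makes $\zeta$ $\frac12$-Lipschitz.

Let $Y_i$ be the integer part of the straight line from $\mathbf z$ to $\mathbf z'$ plus $\zeta(i)$. Let $T_i$ be the integer part of $10Li/L'$ plus an independent copy of $\zeta(i)$. Then $|Y_{i+1}-Y_i|\le1$ and $4\le T_{i+1}-T_i\le11$.

Let $i_0\le i$ and $k=1+\min(i-i_0,L'-i)$. For large $k$, some tent of width comparable to $k$ lies to the right of $i_0$ and has at least half its height at $i$. Varying its two coefficients gives
$$\sup_{y,\tau}\ \mathsf P\big(Y_i=y,\ T_i=\tau\mid\text{values up to }i_0\big)\le Ck^{-3/2}.\tag{21}$$

We avoid bad blocks by the construction of Lipschitz percolation [23]. Identify $(i,j)$, $j\ge0$, with the block $(i,Y_i+j)$. Allow a move up from any bad block, and allow a diagonal move down from any block. Let $Z_i$ be the highest level in column $i$ reachable from level 0.

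Then $(i,Z_i)$ is good and $|Z_{i+1}-Z_i|\le1$. A shortest path to $(i,Z_i)$ has $p\ge Z_i$ upward moves and at most $p$ downward moves. Hence $Z_i\le\mathfrak h(i,Y_i)$.

The protocol leaves the hub of $(i,Y_i+Z_i)$ in period $T_i$, travels to the next hub, and waits there. On $\mathcal A$ it stays inside the torus and joins the hubs of $\mathbf z$ and $\mathbf z'$ in exactly $10L$ periods.

**Step 5: counting encounters.** Put $p_i=\max(\mathfrak h(i,Y_i),\mathfrak h(i,Y_i'))$. Two protocols can meet during stage $i$ only if
$$|T_i-T_i'|\le C,\qquad|Y_i-Y_i'|\le p_i+C.\tag{22}$$
By (20), each such stage costs at most a factor $1+\epsilon_1$, where $\epsilon_1=U^{\beta/10}$.

Surround each such $i$ by the interval of radius $5(p_i+1)$. Select disjoint intervals whose triples cover all of them. The total cost is at most $\prod(1+\epsilon_1)^{C(p_i+1)}$ over the selected intervals. Expanding this product, we bound it by a sum over all families of disjoint intervals with centres $i$ and parameters $p$. Each interval has weight $(1+\epsilon_1)^{C(p+1)}-1$, times the indicator of (22) and of $\mathcal H((i,Y_i),p)\cup\mathcal H((i,Y_i'),p)$.

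For fixed $Y$ and $Y'$, these hole events are independent for disjoint intervals. Each has probability at most $2e^{-3p}$. Apply (21) successively from left to right. Summed over its centre and its size, each interval contributes at most
$$\sum_{p\ge0}\big[(1+\epsilon_1)^{C(p+1)}-1\big]\,2e^{-3p}\,C(p+1)\sum_{k\ge1}k^{-3/2}\le C\epsilon_1.$$
Summing the geometric series gives $\mathbb E[\mathbf 1_{\mathcal A}\mathcal M]\le C$, uniformly in $L$. By the Cauchy-Schwarz inequality, $\mathbb E[\mathbf 1_{\mathcal A}/\mathcal M]\ge c$.

Finally, sum (17) over the $cL^4$ pairs $(\mathbf z,\mathbf z')$. The hubs are distinct, the duration $T$ is the same for all pairs, and all matrix elements are nonnegative. Therefore
$$|\Lambda|+\sum_{x,y}\mathbb E\gamma(x,y)\ge\mathbb E\big\langle a(\mathbf 1)e^{-T(H-E_0)}a^\dagger(\mathbf 1)\big\rangle\ge cL^4.$$
Since $|\Lambda|\le C(LAR)^2$, this proves Proposition 3. $\square$

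### C. The phase boundary

It suffices to consider sequences $U\to0$ along which $\sigma^2/U$ is bounded or tends to infinity.

Suppose $\Delta\le(1-\epsilon)\Delta_*$. Choose $\eta>\eta_c$ with $(1-\epsilon)^2\eta<\eta_c$. Proposition 1 gives $\mathcal P'(\mu_\eta+)<n$, so every $\mu$ of filling $n$ exceeds $\mu_\eta$. Proposition 3 gives (a).

Suppose $\Delta\ge(1+\epsilon)\Delta_*$. Choose $\eta<\eta_c$ with $(1+\epsilon)^2\eta>\eta_c$. Then $\mathcal P'(\mu_\eta-)>n$, so $\mu<\mu_\eta$. Proposition 2 gives (b). This proves the Theorem. $\square$

## IV. Link to simulation and experiment

Restoring $t$ and using the numerical value of $\eta_c$,
$$\frac{\Delta_*}t\approx4.09\,\sqrt{\frac{nU}t}\,\ln\frac tU.$$
In terms of the standard deviation of the site energies, which experiments usually quote, the coefficient is $2.36$. The constant $S$ and the band-edge shift $c_*$ have both cancelled.

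For every fixed $C$, the line $\Delta=C\sqrt{tU}$ eventually lies inside the superfluid. A square-root fit can therefore describe only a limited range of $U$. At unit filling, the effective coefficient in the formula above grows by about $9.4$ per decade of $t/U$. It equals the value 8 of [7] at $t/U\approx7$. A steady upward drift of $\Delta_c/\sqrt{tU}$ is the signature to look for.

These numbers show the trend only. The expansion parameter in the proof is $1/\ln\ln(t/U)$, so corrections may be large at accessible couplings.

## V. Summary

For the two-dimensional Bose-Hubbard model with box disorder, we have proved long-range order below $\Delta_*=\sqrt{6\pi ntU/\eta_c}\,\ln(t/U)$ and decay of correlations above it. The boundary is located to relative accuracy $o(1)$, among all disorder strengths in the range of the Theorem. This replaces the square-root law and fixes the prefactor.

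The phases were identified through the one-body density matrix. We have not computed the superfluid stiffness or the compressibility of the glass, and our positive lower bound on the coherent fraction is not sharp. The critical window and the three-dimensional boundary are not treated.
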